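\documentclass[oneside, 11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{TheoremLetter}{Theorem}
\renewcommand{\theTheoremLetter}{\Alph{TheoremLetter}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\one}{\mathbf{1}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{The $A_2$ exponent of bi-parameter singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We study how the norm of a bi-parameter singular integral on $L^2(w)$ depends on the $A_2$ characteristic of $w$ over rectangles.
  For the double Hilbert transform the best exponent was known to lie between $1$ and $2$. We show that it is neither.

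  It is at least $5/4$, so in two parameters the $A_2$ theorem fails by a power.
  It is at most $3/2$, and this holds for every paraproduct-free operator.
  The upper bound comes from estimates for the bi-parameter square function that are optimal up to logarithms.
  These rest on a count of the overlaps in sparse collections of rectangles.
\end{abstract}
\maketitle

\section{Introduction}

Let $w$ be a weight on $\mathbb{R}^2$, and write $f_R$ for the average of a function $f$ over a set $R$.
The \emph{$A_2$ characteristic} of $w$ is
\begin{align*}
  [w] = \sup_R\, w_R\,(w^{-1})_R,
\end{align*}
where $R$ runs over all axis-parallel rectangles.
When it is finite, product singular integrals such as the double Hilbert transform $H_1H_2$ are bounded on $L^2(w)$, see \cite{FS} and \cite{HPW}.
We define the \emph{$A_2$ exponent} of an operator $T$ as the infimum of all $\gamma$ such that
$\|T\|_{L^2(w)} \leq C_\gamma [w]^\gamma$ for every weight.

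In one parameter the bound is linear.
This is the $A_2$ theorem, proved by S. Petermichl \cite{Pet07} for the Hilbert transform and by T. Hyt\"onen \cite{Hyt} in general.
A. Lerner \cite{Ler13} gave a proof in two steps: dominate the operator by a sum over a sparse collection, and control that sum with weighted maximal functions.
The success of this method is a main reason to study sparse collections of more general sets, as in \cite{Han} and \cite{Rey}.

Both steps break down for rectangles.
Sparse domination fails already for the strong maximal function \cite{BCOR}, and the maximal function with respect to a measure need not be bounded.
The second obstruction is visible in the last example of G. Rey's paper \cite{Rey}:
many rectangles share a point mass, while each of them also has a mass of its own.

Weights of one variable show that the exponent of $H_1H_2$ is at least $1$, and two applications of Petermichl's theorem show that it is at most $2$.
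Tensor products of weights do not decide the question, because their characteristics multiply too.
For general bi-parameter operators the known powers are larger, see \cite{BP}.
There has been recent progress for the strong maximal function: Lerner \cite{Ler26} showed that the linear bound fails by a factor $\sqrt{\log [w]}$,
and S. Ombrosi and Rey \cite{OR} improved on the exponent given by iteration.
As far as we know, neither end of the interval $[1,2]$ had been moved for $H_1H_2$.

In this article we move both. We need some notation to describe the operators involved.

The letters $I$ and $J$ stand for intervals in the first and second variable, so $f_I$ is a function of $y$ and $f_J$ is a function of $x$.
If $I$ is dyadic with halves $I_\pm$ we set $\Delta_I f = \frac12(f_{I_+} - f_{I_-})$, and similarly for $J$.
For a dyadic rectangle $R = I \times J$ let $\Delta_R = \Delta_I\Delta_J$.
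The Haar coefficients of $f$ are $\langle f, h_R\rangle = |R|^{1/2}\Delta_R f$, and its square function is
\begin{align*}
  Sf = \Bigl( \sum_R |\Delta_R f|^2 \one_R \Bigr)^{1/2}.
\end{align*}

\begin{definition}
  A \emph{cancellative shift} is an operator
  \begin{align*}
    \mathbb{S}f = \sum_P \sum_{R, R' \subseteq P} a_{P,R,R'} \langle f, h_R \rangle h_{R'}, \qquad |a_{P,R,R'}| \leq \frac{\sqrt{|R||R'|}}{|P|},
  \end{align*}
  where all rectangles are dyadic, and the sides of $R$ and of $R'$ are fixed fractions of the sides of $P$.
  We call $T$ \emph{paraproduct-free} if it is an average, over pairs of dyadic grids, of sums $\sum_j c_j \mathbb{S}_j$ of cancellative shifts
  with $\sum_j |c_j|$ uniformly bounded.
\end{definition}

The operator $H_1H_2$ is paraproduct-free by \cite{Pet00}.
So is every bi-parameter singular integral for which the paraproduct terms in H. Martikainen's representation theorem \cite{Mar} vanish.

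We can now state the results. Here and below $C$ is an absolute constant.

\begin{TheoremLetter} \label{Upper}
  Every paraproduct-free operator $T$ satisfies
  \begin{align*}
    \|T\|_{L^2(w)} \leq C_T\, [w]^{3/2} \log^C(e[w]).
  \end{align*}
\end{TheoremLetter}

\begin{TheoremLetter} \label{Lower}
  There are weights with arbitrarily large characteristic for which
  \begin{align*}
    \|H_1H_2\|_{L^2(w)} \gtrsim [w]^{5/4} (\log [w])^{-5/2}.
  \end{align*}
\end{TheoremLetter}

Thus the $A_2$ exponent of $H_1H_2$ lies in $[5/4, 3/2]$. We have not determined its exact value.
For the square function we do obtain the exact exponents, and in contrast with Theorem \ref{Lower} they are the same as in one parameter.

\begin{TheoremLetter} \label{Square}
  For all $f \in L^2(w)$ we have
  \begin{align*}
    \|Sf\|_{L^2(w)} &\lesssim [w] \log^C(e[w])\, \|f\|_{L^2(w)}, \\
    \|f\|_{L^2(w)} &\lesssim [w]^{1/2} \log^C(e[w])\, \|Sf\|_{L^2(w)}.
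  \end{align*}
  Neither power of $[w]$ can be lowered.
\end{TheoremLetter}

The upper bounds have a simple source.
Along a nested sequence of intervals, the averages of $w^{-1}$ at a typical point of its mass can double about $[w]$ times.
Iteration allows this to happen in each variable, and so it loses $[w]^2$.
But $u$ doublings in $x$ and $v$ doublings in $y$, seen from the same rectangle, produce a sparse collection with $uv$ members through the point,
which forces $uv \lesssim [w]$ on average.
We show that this product controls the overlap of any suitably selected collection.
The passage from Theorem \ref{Square} to the power $3/2$ is then the one used in one parameter by Petermichl and S. Pott \cite{PP}.

For Theorem \ref{Lower} we start from the one-parameter extremal example, which has about $[w]$ nested generations.
In each generation we replace an interval by $B$ rectangles arranged like those in \cite{Rey}:
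they share a mass of $w$, and each has its own mass of $w^{-1}$.
This multiplies the square of the norm by $B$, and it requires a characteristic of about $B^2$.
The two requirements on the characteristic turn out to add rather than multiply, so we can take $B$ close to $[w]^{1/2}$.

In section \ref{section:embedding} we prove a weighted embedding for Carleson collections of rectangles.

In section \ref{section:haar} we replace Haar coefficients by averages over such a collection, and deduce Theorems \ref{Upper} and \ref{Square}.

Section \ref{section:example} contains the example for Theorem \ref{Lower}, and is independent of the other two.

\section{An embedding for Carleson collections}
\label{section:embedding}

In this section and the next, all intervals and rectangles are dyadic, and $M$ is the dyadic strong maximal operator.
We fix $Q \geq 1$ with $w_R (w^{-1})_R \leq Q$ for all $R$, and set
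\begin{align*}
  \sigma = w^{-1}, \qquad t = \log \sigma, \qquad L = \log(eQ).
\end{align*}
We write $X \lessapprox Y$ for $X \leq CL^C Y$. Jensen's inequality gives $w_R^{-1} \leq e^{t_R} \leq \sigma_R$, so
\begin{align} \label{jensen}
  0 \leq \log \sigma_R - t_R \leq \log Q.
\end{align}

The \emph{Carleson constant} $\|\alpha\|$ of a sequence $\alpha_R \geq 0$ is the best constant in
\begin{align*}
  \sum_{R \subseteq \Omega} \alpha_R |R| \leq \|\alpha\|\, |\Omega|
\end{align*}
over all measurable sets $\Omega$. Integrating over the level sets of $Mg$ gives the unweighted embedding
\begin{align} \label{unweighted}
  \sum_R \alpha_R\, g_R^2\, |R| \leq \|\alpha\| \int (Mg)^2 \lesssim \|\alpha\| \int g^2.
\end{align}

We write $\sigma(E) = \int_E \sigma$ and $\langle \varphi \rangle_R = (\varphi\sigma)_R/\sigma_R$.
We begin with a standard testing estimate and a crude embedding.

\begin{lemma} \label{basic}
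  For every rectangle $R$ and every $\varphi \geq 0$,
  \begin{align}
    \sum_{K \subseteq R} \alpha_K \sigma(K) &\lesssim Q \|\alpha\|\, \sigma(R), \label{testing} \\
    \sum_K \alpha_K \sigma(K) \langle \varphi \rangle_K^{3/2} &\lesssim Q^3 \|\alpha\| \int \varphi^{3/2}\sigma. \label{crude}
  \end{align}
\end{lemma}
\begin{proof}
  By \eqref{jensen} we have $\sigma_K \leq Qe^{t_K} \leq Q (\sigma^{1/2})_K^2$. So \eqref{testing} follows from \eqref{unweighted} with $g = \sigma^{1/2}\one_R$.

  Let $f = \varphi\sigma$. Since $\sigma_K^{-1/2} \leq e^{-t_K/2} \leq (w^{1/4})_K^2$ and $f_K \leq Mf$ on $K$,
  \begin{align*}
    \sigma_K \langle \varphi \rangle_K^{3/2} = \sigma_K^{-1/2} f_K^{3/2} \leq \bigl( (Mf)^{3/4} w^{1/4} \bigr)_K^2.
  \end{align*}
  Hence the left side of \eqref{crude} is at most $C\|\alpha\| \int (Mf)^{3/2} w^{1/2}$.
  Buckley's theorem \cite{Buc} says that the one-parameter maximal operator has norm at most $C_p [u]_{A_p}^{1/(p-1)}$ on $L^p(u)$.
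  We apply it in each variable, with $p = 3/2$ and $u = w^{1/2}$, whose $A_{3/2}$ characteristic is at most $Q^{1/2}$.
  This bounds the last integral by $CQ^3 \int f^{3/2} w^{1/2} = CQ^3\int \varphi^{3/2}\sigma$.
\end{proof}

The \emph{level} of a rectangle is the integer $k(R) = \lfloor \log_2 \sigma_R \rfloor$.
For a collection $\mathcal{S}$, let $\mathcal{S}_k$ consist of its members of level $k$, and let $\sh(\mathcal{S})$ be the union of its members.
We call a finite collection $\mathcal{S}$ \emph{reduced} if, for every $k$,
\begin{itemize}
  \item no member of $\mathcal{S}_k$ contains another, and
  \item at most half of each $R \in \mathcal{S}_k$ is covered by taller members of $\mathcal{S}_k$.
\end{itemize}
The second condition is that of C\'ordoba and R. Fefferman \cite{CF}. The first plays a central role in \cite{OR}.
The next lemma is the geometric core of the upper bounds.

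\begin{lemma} \label{overlap}
  If $\mathcal{S}$ is reduced, then there are sets $G(R) \subseteq R$ with $\sigma(R \setminus G(R)) \leq \frac14 Q^{-6}\sigma(R)$ such that
  \begin{align*}
    \int \Bigl( \sum_{R \in \mathcal{S}} \one_{G(R)} \Bigr)^2 \sigma \lessapprox Q \sum_{R \in \mathcal{S}} \sigma(R).
  \end{align*}
\end{lemma}
\begin{proof}
  We first check that $\mathcal{S}$ is Carleson.
  For $R \in \mathcal{S}_k$ let $E(R)$ be the set of points of $R$ that lie in no taller member of $\mathcal{S}_k$ and satisfy $\sigma \leq 8\sigma_R$ and $w \leq 8w_R$.
  Then $|E(R)| \geq |R|/4$.
  For fixed $k$ these sets are pairwise disjoint, because members of $\mathcal{S}_k$ of equal height are disjoint.
  On them we have $2^{k-3}/Q \leq \sigma \leq 2^{k+4}$.
  So every point is in $O(L)$ of the sets $E(R)$, and $\one_{\mathcal{S}}$ has Carleson constant $O(L)$. By \eqref{testing},
  \begin{align} \label{nested}
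    \sum_{R' \in \mathcal{S},\, R' \subseteq R} \sigma(R') \lesssim LQ\,\sigma(R).
  \end{align}

  Now fix $R = I \times J \in \mathcal{S}$.
  The \emph{principal} subintervals of $I$ are $I$ itself and, whenever $I'$ is principal, the maximal $I'' \subset I'$ with $\sigma_{I'' \times J} > 2\sigma_{I' \times J}$.
  The latter cover at most half of $I'$, and they satisfy $\sigma_{I'' \times J} \leq 4\sigma_{I' \times J}$.
  If $u_R(x)$ is the number of principal intervals containing $x$, then
  \begin{align} \label{growth}
    \sigma_{I' \times J} \leq 4^{u_R(x)} \sigma_R \quad \text{whenever } x \in I' \subseteq I.
  \end{align}
  Define $v_R(y)$ in the same way with the variables exchanged.
  The products of principal intervals have pairwise disjoint subsets with a quarter of their area, so \eqref{testing} gives
  \begin{align} \label{product}
    \int_R u_R(x) v_R(y)\, \sigma \lesssim Q\,\sigma(R).
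  \end{align}

  For integers $c$ and $k$, let $\mathcal{I}_{c,k}$ be the set of $I' \subseteq I$ such that $k(I' \times J) = c$ and $I' \times J' \in \mathcal{S}_k$ for some $J' \supseteq J$.
  As $\mathcal{S}$ is reduced, $J'$ is determined by $I'$, and a strictly smaller member of $\mathcal{I}_{c,k}$ comes from a strictly taller rectangle.
  Therefore the members of $\mathcal{I}_{c,k}$ strictly inside $I'$ cover at most half of $I'$.

  Let $n_{c,k}(x)$ count the members of $\mathcal{I}_{c,k}$ containing $x$, and let $s$ be a positive integer.
  The set $\{n_{c,k} > s\}$ is a union of members, and its length is at most $2^{-s}$ times the total length of the maximal ones.
  All the averages $\sigma_{I' \times J}$ with $I' \in \mathcal{I}_{c,k}$ agree up to a factor $2$, so
  \begin{align} \label{tail}
    \sigma(\{n_{c,k} > s\} \times J) \leq 2^{1-s}\sigma(R).
  \end{align}

  Let $N = C_0Q^7$ and $s = \lceil C_1 L\rceil$. Define $G(R)$ as the set of $(x,y) \in R$ such that
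  \begin{enumerate}
    \item $u_R(x)v_R(y) \leq N$;
    \item $\sigma_{I' \times J} \geq \sigma_R/N$ and $\sigma_{I \times J'} \geq \sigma_R/N$ whenever $x \in I' \subseteq I$ and $y \in J' \subseteq J$;
    \item $n_{c,k}(x) \leq s$ whenever $|c - k(R)| \leq 4N$ and $|k - c| \leq 4N$.
  \end{enumerate}
  The first condition fails on a fraction $O(Q/N)$ of $\sigma(R)$, by \eqref{product}.
  The second fails on a fraction at most $2/N$, as one sees by summing over the maximal intervals that violate it.
  The third fails on a fraction $O(N^2 2^{-s})$, by \eqref{tail}.
  Choosing $C_0$ and then $C_1$ large gives the required bound for $\sigma(R \setminus G(R))$.
  By \eqref{growth} and the first two conditions, if $(x,y) \in G(R)$, $x \in I' \subseteq I$ and $y \in J' \subseteq J$, then
  \begin{align} \label{levels}
    \begin{split}
      |k(I' \times J) - k(R)| &\leq \min(4N, CL\,u_R(x)), \\
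      |k(I \times J') - k(R)| &\leq \min(4N, CL\,v_R(y)).
    \end{split}
  \end{align}

  It remains to count overlaps. Fix a point $p = (x,y)$, and for $\ell = 1, 2, 4, \dots$ set
  \begin{align*}
    \mathcal{F}_\ell = \{R \in \mathcal{S} :\, p \in G(R),\ \ell \leq v_R(y) < 2\ell\}.
  \end{align*}
  Only $O(L)$ of these collections are non-empty. Among any two rectangles containing $p$, one is at least as wide as the other. So
  \begin{align} \label{pairs}
    \Bigl( \sum_{R\in\mathcal{S}} \one_{G(R)}(p) \Bigr)^2 \lesssim L \sum_\ell (\#\mathcal{F}_\ell)^2
    \lesssim L \sum_\ell \sum_{I \times J \in \mathcal{F}_\ell} \#\{I' \times J' \in \mathcal{F}_\ell :\, I' \subseteq I\}.
  \end{align}

  Fix $R = I \times J \in \mathcal{F}_\ell$ and let $R' = I' \times J' \in \mathcal{F}_\ell$ with $I' \subseteq I$.
  Either $R' \subseteq R$ or $J' \supset J$.
  In the second case $K = I' \times J$ is a vertical strip of $R$ and a horizontal strip of $R'$, and it contains $p$.
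  Let $c = k(K)$. Applying \eqref{levels} to $R$ and to $R'$, and using $v_{R'}(y) \leq 2v_R(y)$, we get
  \begin{align*}
    |c - k(R)| \lesssim L\,u_R(x) \quad\text{and}\quad |k(R') - c| \lesssim L\,v_R(y).
  \end{align*}
  So the pair $(c, k(R'))$ takes $O(L^2 u_R(x) v_R(y))$ values.
  Both differences are also at most $4N$, so by the third condition each value is taken by at most $s$ rectangles $R'$.
  Hence the right side of \eqref{pairs} is at most
  \begin{align*}
    CL \sum_{R \in \mathcal{S}} \one_R(p) \Bigl( \sum_{R' \in \mathcal{S},\, R' \subseteq R} \one_{R'}(p) + L^3 u_R(x) v_R(y) \Bigr).
  \end{align*}
  Integrate against $\sigma$, and use \eqref{nested} and \eqref{product}.
\end{proof}

We can now upgrade the testing estimate \eqref{testing} to an embedding, losing only logarithms.

\begin{theorem} \label{embedding}
  For every sequence $\alpha_R \geq 0$ and every function $f$,
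  \begin{align*}
    \sum_R \alpha_R \frac{|f_R|^2}{\sigma_R} |R| \lessapprox Q \|\alpha\| \int |f|^2 w.
  \end{align*}
\end{theorem}
\begin{proof}
  We may assume that $\alpha$ is finitely supported, that $\|\alpha\| = 1$, and that $f = \varphi\sigma$ with $\varphi \geq 0$.
  We have to bound $\sum_R \alpha_R \sigma(R) \langle \varphi \rangle_R^2$.

  For $\lambda \in 2^{\mathbb{Z}}$ let
  \begin{align*}
    \varphi_\lambda = \varphi \one_{\{\lambda/4 < \varphi \leq Q^6\lambda\}} \quad\text{and}\quad \varphi^\lambda = \varphi \one_{\{\varphi > Q^6\lambda\}}.
  \end{align*}
  If $\lambda < \langle \varphi \rangle_R \leq 2\lambda$, then $\langle \varphi^\lambda \rangle_R > \lambda/4$ or $\langle \varphi_\lambda \rangle_R > \lambda/2$.
  By \eqref{crude}, the rectangles of the first kind contribute at most
  \begin{align*}
    C\sum_\lambda \lambda^{1/2} Q^3 \int_{\{\varphi > Q^6\lambda\}} \varphi^{3/2}\sigma \lesssim \int \varphi^2\sigma.
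  \end{align*}
  Let $\mathcal{R}$ be the collection of rectangles of the second kind in the support of $\alpha$, for a fixed $\lambda$.
  Since $\sum_\lambda \varphi_\lambda^2 \lesssim L\varphi^2$, it suffices to show that
  \begin{align} \label{weak}
    \lambda^2 \sum_{R \in \mathcal{R}} \alpha_R \sigma(R) \lessapprox Q \int \varphi_\lambda^2\, \sigma.
  \end{align}

  For each $k$, go through the maximal members of $\mathcal{R}_k$ in order of decreasing height,
  and keep a rectangle if at most half of it is covered by those already kept.
  The result is a reduced collection $\mathcal{S} \subseteq \mathcal{R}$.
  We have $M\one_{\sh(\mathcal{S}_k)} \geq 1/2$ on $\sh(\mathcal{R}_k)$, so
  \begin{align*}
    \sum_{R \in \mathcal{R}} \alpha_R \sigma(R) \leq \sum_k 2^{k+1} |\sh(\mathcal{R}_k)| \lesssim \sum_k 2^k |\sh(\mathcal{S}_k)| \leq \sum_{R \in \mathcal{S}} \sigma(R) =: \Sigma.
  \end{align*}
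  Take the sets $G(R)$ from Lemma \ref{overlap}. As $\varphi_\lambda \leq Q^6\lambda$, we have $\int_{G(R)} \varphi_\lambda\sigma \geq \lambda\sigma(R)/4$ for every $R \in \mathcal{S}$. Thus
  \begin{align*}
    \frac{\lambda\Sigma}{4} \leq \int \varphi_\lambda \sum_{R \in \mathcal{S}} \one_{G(R)}\, \sigma \lessapprox \|\varphi_\lambda\|_{L^2(\sigma)} (Q\Sigma)^{1/2},
  \end{align*}
  and \eqref{weak} follows.
\end{proof}

\section{From Haar coefficients to averages}
\label{section:haar}

In place of sparse domination we use a one-variable inequality that trades Haar coefficients of a function for its averages, weighted by Haar coefficients of $t$.
The inequality allows an extra factor $\omega$, and this is what lets us apply it a second time in the other variable.
The same role is played by K. Merryfield's lemma \cite{Mer} in the theory of product Hardy spaces.
The proof is a Bellman function argument, based on the following convexity estimate.

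\begin{lemma} \label{convex}
  Let $0 < \varepsilon \leq 1/2$, and let $F_\pm \in \mathbb{R}$ and $\sigma_\pm > 0$ have arithmetic means $F$ and $\sigma$.
  Set $G = F^2\sigma^{\varepsilon - 1}$, $G_\pm = F_\pm^2\sigma_\pm^{\varepsilon - 1}$ and $d = G_+ + G_- - 2G$. Then
  \begin{align*}
    (F_+ - F_-)^2 \sigma^{\varepsilon - 1} + \bigl(\sqrt{G_+} - \sqrt{G_-}\bigr)^2 \lesssim d/\varepsilon.
  \end{align*}
\end{lemma}
\begin{proof}
  Write $\sigma_\pm = \sigma(1 \pm \xi)$, $r = \sigma^{1-\varepsilon}$, $r_\pm = \sigma_\pm^{1-\varepsilon}$ and $\bar r = (r_+ + r_-)/2$.
  Then $r_\pm \leq 2r$ and
  \begin{align*}
    |r_+ - r_-| \leq 2|\xi| r, \qquad |\sqrt{r_+} - \sqrt{r_-}| \leq 2|\xi|\sqrt{r}, \qquad r/2 \leq \bar r \leq r(1 - \varepsilon \xi^2/4).
  \end{align*}
  The last inequality holds because all the non-constant even terms in the binomial series of $(1+\xi)^{1-\varepsilon}$ are negative.
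  With $\psi = F/\bar r$ and $e_\pm = F_\pm - r_\pm\psi$ we have
  \begin{align*}
    d = \frac{e_+^2}{r_+} + \frac{e_-^2}{r_-} + 2F^2\Bigl( \frac{1}{\bar r} - \frac1r \Bigr)
    \gtrsim \frac{e_+^2}{r_+} + \frac{e_-^2}{r_-} + \varepsilon \xi^2\psi^2 r.
  \end{align*}
  The claim now follows from the identities
  \begin{align*}
    F_+ - F_- &= (r_+ - r_-)\psi + e_+ - e_-, \\
    \frac{F_+}{\sqrt{r_+}} - \frac{F_-}{\sqrt{r_-}} &= (\sqrt{r_+} - \sqrt{r_-})\psi + \frac{e_+}{\sqrt{r_+}} - \frac{e_-}{\sqrt{r_-}}. \qedhere
  \end{align*}
\end{proof}

\begin{lemma} \label{transfer}
  Let $F$, $\omega$, $t$ and $\sigma > 0$ be real functions on an interval $I_0$, all constant on its dyadic subintervals of some fixed length.
  Suppose that $0 \leq \log\sigma_I - t_I \leq L$ for all $I \subseteq I_0$. Then
  \begin{align*}
    \sum_{I \subseteq I_0} \frac{|\Delta_I F|^2}{\sigma_I}\, \omega_I^2\, |I|
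    \lesssim L \int_{I_0} \frac{F^2\omega^2}{\sigma}
    + L^2 \sum_{I \subseteq I_0} \sum_\pm \frac{F_{I_\pm}^2}{\sigma_{I_\pm}} \bigl( \omega_I^2 |\Delta_I t|^2 + |\Delta_I \omega|^2 \bigr) |I|.
  \end{align*}
\end{lemma}
\begin{proof}
  Let $\varepsilon = 1/(2L)$. Since $t_{I_\pm} \leq \log(2\sigma_I) \leq t_I + L + \log 2$, we have $\varepsilon|\Delta_I t| \leq 1$.
  So $e^{-\varepsilon t_I}$ is comparable to $\sigma_I^{-\varepsilon}$ and to both $\sigma_{I_\pm}^{-\varepsilon}$.

  Fix $I$. Let $G$ and $V$ be the values of $F_I^2\sigma_I^{\varepsilon-1}$ and $\omega_I e^{-\varepsilon t_I/2}$,
  let $G_\pm$ and $V_\pm$ be their values at $I_\pm$, and let $d = G_+ + G_- - 2G$. Then
  \begin{align} \label{identity}
    \begin{split}
      G_+V_+^2 + G_-V_-^2 - 2GV^2 = dV^2 &+ \tfrac12(G_+ + G_-)(V_+^2 + V_-^2 - 2V^2) \\
      &+ \tfrac12(G_+ - G_-)(V_+^2 - V_-^2).
    \end{split}
  \end{align}
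  Define $\delta \geq 0$ by $\delta^2 = e^{-\varepsilon t_I}(\omega_I^2|\Delta_I t|^2 + |\Delta_I\omega|^2)$.
  We have $|V_\pm - V| \lesssim \delta$, and hence $|V_+^2 - V_-^2| \lesssim \delta|V| + \delta^2$. Also
  \begin{align*}
    e^{\varepsilon t_I}(V_+^2 + V_-^2) = 2(\omega_I^2 + |\Delta_I\omega|^2)\cosh(\varepsilon\Delta_I t) - 4\omega_I\,\Delta_I\omega\,\sinh(\varepsilon\Delta_I t),
  \end{align*}
  so $V_+^2 + V_-^2 - 2V^2 \geq -C\delta^2$.
  Finally, $|G_+ - G_-|$ is at most $G_+ + G_-$, and by Lemma \ref{convex} it is also at most $C\bigl((G_+ + G_-)d/\varepsilon\bigr)^{1/2}$.
  Inserting these bounds in \eqref{identity} and using Young's inequality, we obtain
  \begin{align*}
    \tfrac12 dV^2 \leq \bigl( G_+V_+^2 + G_-V_-^2 - 2GV^2 \bigr) + C\varepsilon^{-1}(G_+ + G_-)\delta^2.
  \end{align*}
  Multiply by $|I|/2$ and sum over $I$. The first term on the right telescopes to at most $C\int F^2\omega^2/\sigma$.
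  By Lemma \ref{convex} we have $dV^2 \gtrsim \varepsilon|\Delta_I F|^2\omega_I^2/\sigma_I$, which finishes the proof.
\end{proof}

Theorems \ref{Upper} and \ref{Square} both follow from the next estimate. Note that iterating its one-parameter version would give $Q^2$.

\begin{theorem} \label{master}
  For every $f \in L^2(w)$,
  \begin{align} \label{master:ineq}
    \sum_R \frac{|\Delta_R f|^2}{\sigma_R} |R| \lessapprox Q \int |f|^2 w.
  \end{align}
\end{theorem}
\begin{proof}
  It suffices to treat real $f$, and to sum over the rectangles inside a fixed dyadic rectangle whose sides are at least a fixed small length.
  Replace $f$ and $\sigma$ by their averages over a fine dyadic grid.
  This does not change the sum, and by Jensen's inequality it increases neither $\int f^2/\sigma$ nor the dyadic characteristic.
  So we may assume that $f$ and $\sigma$ are constant on the cells of that grid. As before $t = \log\sigma$.

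  We first record some one-parameter facts.
  On each horizontal line $\sigma$ has $A_2$ characteristic at most $Q$, so $e^{|t - t_I|}$ has average at most $2Q$ over $I$.
  The variance of $t$ over $I$ is then $O(L^2)$.
  The same holds on vertical lines. With $\gamma_I(y) = \Delta_I t$ and $\beta_J(x) = \Delta_J t$, Parseval's identity gives
  \begin{align} \label{bmo}
    \sum_{I' \subseteq I} \gamma_{I'}(y)^2 |I'| \lesssim L^2|I| \quad\text{and}\quad \sum_{J' \subseteq J} \beta_{J'}(x)^2 |J'| \lesssim L^2|J|.
  \end{align}
  Theorem \ref{embedding} contains its (classical) one-parameter version. Combined with \eqref{bmo}, this gives
  \begin{align} \label{lines}
    \iint f^2 w \gtrapprox \frac1Q \int \sum_I \sum_\pm \frac{f_{I_\pm}^2}{\sigma_{I_\pm}} \gamma_I^2 |I| \,dy
    + \frac1Q \int \sum_J \sum_\pm \frac{f_{J_\pm}^2}{\sigma_{J_\pm}} \beta_J^2 |J| \,dx.
  \end{align}

  Below, $I'$ and $J'$ denote halves of $I$ and $J$.
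  For each $I$, apply Lemma \ref{transfer} in the variable $y$ to the functions $\Delta_I f$, $1$, $t_I$ and $\sigma_I$.
  Its hypothesis holds by \eqref{jensen}. We get
  \begin{align} \label{step1}
    \sum_R \frac{|\Delta_R f|^2}{\sigma_R}|R| \lessapprox \int \sum_I \frac{|\Delta_I f|^2}{\sigma_I}|I| \,dy
    + \sum_{J'} |J'| \sum_I \frac{|\Delta_I f_{J'}|^2}{\sigma_{I \times J'}} (\beta_J)_I^2\, |I|.
  \end{align}
  The first term is $\lessapprox Q\iint f^2w$, by Lemma \ref{transfer} on each horizontal line (with $\omega = 1$) and \eqref{lines}.

  For the second term, fix $J'$ and apply Lemma \ref{transfer} in the variable $x$ to the functions $f_{J'}$, $\beta_J$, $t_{J'}$ and $\sigma_{J'}$.
  After summing over $J'$, the integrals that appear are controlled by \eqref{lines}. What remains is, up to a power of $L$,
  \begin{align*}
    \sum_{R' = I' \times J'} \alpha_{R'} \frac{f_{R'}^2}{\sigma_{R'}} |R'|, \qquad
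    \alpha_{R'} = (\beta_J)_I^2\, (\gamma_I)_{J'}^2 + |\Delta_I \beta_J|^2.
  \end{align*}
  By Theorem \ref{embedding}, we only need to check that $\|\alpha\| \lessapprox 1$.

  Let $\Omega$ be a set of finite measure and let $\widetilde\Omega = \{M\one_\Omega \geq 1/4\}$.
  If $R' \subseteq \Omega$ then $I$ is contained in $X_J = \{x :\, \{x\} \times J \subseteq \widetilde\Omega\}$.
  For fixed $J'$, the sequence $(\gamma_I)_{J'}^2$ has one-parameter Carleson constant $O(L^2)$, by \eqref{bmo} and Jensen's inequality.
  So the one-parameter version of \eqref{unweighted} and Bessel's inequality, both applied to $\beta_J\one_{X_J}$, give
  \begin{align*}
    \sum_{R' \subseteq \Omega} \alpha_{R'}|R'| \lesssim L^2 \sum_J |J| \int_{X_J} \beta_J(x)^2 \,dx \lesssim L^4 |\widetilde\Omega| \lesssim L^4|\Omega|.
  \end{align*}
  In the second inequality we used \eqref{bmo} on each vertical line.
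\end{proof}

Since $w$ and $\sigma$ have the same characteristic, \eqref{master:ineq} also holds with their roles exchanged.

\begin{proof}[Proof of Theorem \ref{Square}]
  We have $\|Sf\|_{L^2(w)}^2 = \sum_R |\Delta_R f|^2 w_R |R|$ and $w_R \leq Q/\sigma_R$, so the first inequality follows from \eqref{master:ineq}.
  For the second, let $g$ be a finite Haar sum. Such functions are dense in $L^2(\sigma)$, and
  \begin{align*}
    \Bigl| \int fg \Bigr| \leq \|Sf\|_{L^2(w)} \Bigl( \sum_R \frac{|\Delta_R g|^2}{w_R}|R| \Bigr)^{1/2} \lessapprox Q^{1/2} \|Sf\|_{L^2(w)} \|g\|_{L^2(\sigma)}.
  \end{align*}

  The first power is optimal for weights of one variable \cite{HTV}, so the power of $Q$ in \eqref{master:ineq} is optimal too.
  Applying the second inequality to partial sums of $\sum_R w_R^{-1} \langle g, h_R\rangle h_R$ gives back \eqref{master:ineq} with $w$ and $\sigma$ exchanged.
  Hence the second power is also optimal.
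\end{proof}

\begin{proof}[Proof of Theorem \ref{Upper}]
  It suffices to treat a cancellative shift.
  For each $P$, the rectangles $R$ in its definition form a partition of $P$, as do the rectangles $R'$.
  Moreover, each rectangle occurs as $R$ for one $P$, and as $R'$ for one $P$. By the Cauchy--Schwarz inequality,
  \begin{align*}
    |\langle \mathbb{S}f, g \rangle| &\leq \sum_P \frac{1}{|P|} \Bigl( \sum_R |\Delta_R f||R| \Bigr) \Bigl( \sum_{R'} |\Delta_{R'} g||R'| \Bigr) \\
    &\leq \sum_P (\sigma_P w_P)^{1/2} \Bigl( \sum_R \frac{|\Delta_R f|^2}{\sigma_R}|R| \Bigr)^{1/2} \Bigl( \sum_{R'} \frac{|\Delta_{R'} g|^2}{w_{R'}}|R'| \Bigr)^{1/2} \\
    &\lessapprox Q^{3/2} \|f\|_{L^2(w)} \|g\|_{L^2(\sigma)},
  \end{align*}
  where the last step uses \eqref{master:ineq} twice. The constant depends neither on the shift nor on the grids.
\end{proof}

\section{Breaking the linear bound}
\label{section:example}

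We build the example on a torus of large dimension, and bring it to the plane by substituting lacunary frequencies.
This device goes back to J. Bourgain \cite{Bou}, and related constructions of weights appear in \cite{KT} and \cite{DPTV}.
In our version the frequencies within each generation increase in $x$ and decrease in $y$.
The effect is that a rectangle resolves a run of consecutive coordinates.

Fix a large integer $B$. The implicit constants below do not depend on it. Identify $\mathbb{T}$ with $[-1/2,1/2)$, and let
\begin{align*}
  \rho(\zeta) = \frac{c_B}{|\zeta| + B^{-3}}, \qquad c_B = \frac{1}{2\log(1 + B^3/2)},
\end{align*}
so that $\int_{\mathbb{T}} \rho = 1$. A direct computation shows that the periodic extension of $\rho$ satisfies
\begin{align} \label{A1}
  \rho_I \lesssim \log B\, \min_I \rho \quad \text{for every interval } I \subset \mathbb{R}.
\end{align}

By a \emph{run} we mean a possibly empty set of consecutive integers in $\{1, \dots, B\}$.
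For a run $X$ and $z \in \mathbb{T}^B$ let $P_X(z) = \prod_{k \in X} \rho(z_k)$.
Let $P = P_{\{1,\dots,B\}}$ and $P^* = \max_X P_X$, and define
\begin{align*}
  v = 1 + B^{-1}P + B^{-3}\sum_{X \neq \emptyset} P_X, \qquad U = \{z :\, P^*(z) \leq 4B,\ |z_1| \geq 1/4\}.
\end{align*}
Note that $\int v \leq 3$. The term $B^{-1}P$ will be the shared mass of $w$, and $U$ will carry the mass of $w^{-1}$.

We call a product probability measure $\mu = \mu_1 \times \dots \times \mu_B$ on $\mathbb{T}^B$ \emph{admissible} if there is a run $Y$ with the following properties.
For $k \notin Y$ the factor $\mu_k$ is Lebesgue measure.
For $k \in Y$ it is a point mass, except that at the two ends of $Y$ we only require $\mu_k(\rho) \lesssim \log B \min_{\supp \mu_k} \rho$.
Here $\mu(g)$ denotes $\int g\,d\mu$.

\begin{lemma} \label{block:weight}
  If $\mu$ is admissible, then $\mu(v)\mu(1/v) \lesssim B^2\log^2 B$.
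  If moreover the support of $\mu$ meets $\{P^* \leq 5B\}$, then $\mu(v) \lesssim \log^2 B$.
\end{lemma}
\begin{proof}
  For any $z \in \supp\mu$ and any run $X$ we have $\mu(P_X) \lesssim \log^2 B\, P_{X \cap Y}(z)$.
  There are at most $B^2$ non-empty runs, so
  \begin{align*}
    \mu(v) \lesssim \log^2 B\, \bigl(1 + B^{-1}P^*(z)\bigr) \lesssim B^2\log^2 B\; v(z).
  \end{align*}
  Both claims follow.
\end{proof}

For a probability density $\chi$ on $\mathbb{T}^B$ with marginals $g_1, \dots, g_B$, set
\begin{align*}
  \Pi\chi(z) = \sum_{k=1}^B (g_k(z_k) - 1).
\end{align*}
The next lemma gives the gain in each generation.

\begin{lemma} \label{block:gain}
  We have $1/4 \leq |U| \leq 1/2$, and the density $\chi = \one_U/|U|$ satisfies
  \begin{align*}
    \int_{\mathbb{T}^B \setminus U} (\Pi\chi)^2\, v \gtrsim B.
  \end{align*}
\end{lemma}
\begin{proof}
  The products $P_X$ over runs with a given first element form a positive martingale with mean $1$.
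  By Doob's inequality $|\{P^* > 4B\}| \leq B \cdot (4B)^{-1}$, which gives the first claim.

  Let $Z = \{\rho > 4B\} \subset \mathbb{T}$. Then $|Z| \leq 1/(4B)$.
  For large $B$ the set $Z$ contains $[-B^{-2}, B^{-2}]$, so $\int_Z \rho \geq 1/3$.
  Each marginal $g_k$ vanishes on $Z$. It is also a non-decreasing function of $|\zeta|$, since $U$ is preserved when we increase $|z_k|$.
  As $\rho$ is decreasing in $|\zeta|$, Chebyshev's integral inequality on $\mathbb{T} \setminus Z$ gives
  \begin{align*}
    \int g_k\, \rho \leq \frac{1}{1 - |Z|} \int_{\mathbb{T} \setminus Z} \rho \leq \frac34.
  \end{align*}
  Hence $\int \Pi\chi\, P \leq -B/4$, and so $\int (\Pi\chi)^2 P \geq B^2/16$.
  The part of this integral over $U$ is negligible, because $|\Pi\chi| \leq 3B$ and $\int_U P \leq (2/3)^B$.
  The claim follows from $v \geq P/B$.
\end{proof}

We now chain $A = B^2$ generations. We will need a continuous weight, so for small $\delta > 0$ we set
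\begin{align*}
  \theta = \max\bigl(0, 1 - \delta^{-1}\operatorname{dist}(\cdot, U)\bigr), \qquad \kappa = \Bigl(\int\theta\Bigr)^{-1}, \qquad \chi = \kappa\theta.
\end{align*}
The set $U$ is closed. So if $\delta$ is small enough, then $3/2 \leq \kappa \leq 4$ and $P^* \leq 5B$ on the support of $\chi$.
For $z = (z^1, \dots, z^A) \in (\mathbb{T}^B)^A$ define
\begin{align*}
  \Sigma_{A+1} = A, \qquad \Sigma_m = \frac{1 - \theta(z^m)}{v(z^m)} + \chi(z^m)\Sigma_{m+1}, \qquad W = \frac{1}{\Sigma_1}.
\end{align*}
These functions are continuous, positive, and even in each coordinate. By the convexity of $s \mapsto 1/s$,
\begin{align} \label{recursion}
  \Sigma_m \leq \frac{1}{v(z^m)} + \chi(z^m)\Sigma_{m+1} \quad\text{and}\quad \frac{1}{\Sigma_m} \leq v(z^m) + \frac{2}{3\Sigma_{m+1}}.
\end{align}
In particular $\int \Sigma_m \leq 2A$ and $\int 1/\Sigma_m \leq 9$ for every $m$.

Given signs $\epsilon_1, \dots, \epsilon_A$, let $T_\epsilon$ be the following Fourier multiplier on $(\mathbb{T}^B)^A$.
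Its symbol is $1$ at the origin.
For $n = (n^1, \dots, n^A) \neq 0$, let $m$ be the last index with $n^m \neq 0$, and let $k_-$ and $k_+$ be the first and last indices with $n^m_k \neq 0$.
The symbol at $n$ is then
\begin{align*}
  \epsilon_m \sgn(n^m_{k_-}) \sgn(n^m_{k_+}).
\end{align*}

\begin{lemma} \label{torus}
  If $\delta$ is small enough, then $\|T_\epsilon\|_{L^2(W)} \gtrsim B^{5/2}$ for some choice of signs.
\end{lemma}
\begin{proof}
  Let $F = A\chi(z^1) \cdots \chi(z^A)$. Then $0 \leq F \leq \Sigma_1$, so $\int F^2W \leq \int F = A$.

  Averaging over all reflections of the coordinates is a contraction on $L^2(W)$, and it fixes $F$.
  Applied to $T_\epsilon F$, it replaces the symbol by $0$ when $k_- < k_+$ and by $\epsilon_m$ when $k_- = k_+$. So it produces the function
  \begin{align*}
    A + A\sum_{m=1}^A \epsilon_m\, \chi(z^1) \cdots \chi(z^{m-1})\, \Pi\chi(z^m).
  \end{align*}
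  Taking the mean over all signs, we find a choice with
  \begin{align} \label{signs}
    \|T_\epsilon F\|_{L^2(W)}^2 \geq A^2 \sum_{m=1}^A \int \chi(z^1)^2 \cdots \chi(z^{m-1})^2\, \Pi\chi(z^m)^2\, W.
  \end{align}

  By dominated convergence, as $\delta \to 0$ each integral tends to its value for $\theta = \one_U$ and $\kappa = 1/|U|$.
  In that case, consider the set where $z^1, \dots, z^{m-1} \in U$ and $z^m \notin U$.
  There $W = \kappa^{1-m}v(z^m)$, and $\chi(z^l) = \kappa$ for $l < m$.
  The powers of $\kappa$ cancel against $|U|^{m-1}$, so the $m$-th integral is at least $\int_{\mathbb{T}^B \setminus U} (\Pi\chi)^2 v$.
  By Lemma \ref{block:gain}, the right side of \eqref{signs} is therefore $\gtrsim A^3B$ for small $\delta$.
  Thus $\|T_\epsilon\|_{L^2(W)}^2 \gtrsim A^2B = B^5$.
\end{proof}

It remains to pass to the plane.

\begin{proof}[Proof of Theorem \ref{Lower}]
  Fix $\delta$ and $\epsilon$ as in Lemma \ref{torus}. For a large integer $N$, define $z_N : \mathbb{R}^2 \to (\mathbb{T}^B)^A$ by
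  \begin{align*}
    z^m_k = N^{mB + k}\, x + \epsilon_m N^{(m+1)B + 1 - k}\, y \pmod 1,
  \end{align*}
  and let $w_N = W \circ z_N$. The character with frequency $n$ pulls back to a character with some frequency $(\xi(n), \eta(n)) \in \mathbb{Z}^2$.
  For fixed $n \neq 0$ and large $N$, the signs of $\xi(n)$ and $\eta(n)$ are $\sgn(n^m_{k_+})$ and $\epsilon_m\sgn(n^m_{k_-})$.

  Let $\psi \neq 0$ be a Schwartz function with Fourier support in $(0,1)^2$.
  For every trigonometric polynomial $\Phi$ and all large $N$,
  \begin{align*}
    H_1H_2\bigl(\psi \cdot \Phi \circ z_N\bigr) = -\psi \cdot (T_\epsilon\Phi) \circ z_N.
  \end{align*}
  By the Riemann--Lebesgue lemma, $\int |\psi|^2\, \Psi \circ z_N \to \|\psi\|_2^2 \int \Psi$ for every continuous $\Psi$.
  Taking $\Psi = |\Phi|^2W$ and $\Psi = |T_\epsilon\Phi|^2W$ we obtain
  \begin{align} \label{norm}
    \liminf_{N \to \infty} \|H_1H_2\|_{L^2(w_N)} \geq \|T_\epsilon\|_{L^2(W)} \gtrsim B^{5/2}.
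  \end{align}

  We claim that
  \begin{align} \label{char}
    \limsup_{N \to \infty}\, [w_N] \lesssim B^2\log^2 B.
  \end{align}
  Take any rectangles $R_N = I_N \times J_N$, along any sequence $N \to \infty$.
  Let $\nu_N$ be the image under $z_N$ of normalized Lebesgue measure on $R_N$.
  After passing to a subsequence, the images of the centers converge to a point $z_0$, and for each coordinate $(m,k)$ the limits
  \begin{align*}
    a^m_k = \lim N^{mB+k}|I_N| \quad\text{and}\quad b^m_k = \lim N^{(m+1)B+1-k}|J_N|
  \end{align*}
  exist in $[0,\infty]$. Call a coordinate \emph{slow} if both limits are finite.

  If $n$ involves a coordinate that is not slow, then $|\xi(n)||I_N|$ or $|\eta(n)||J_N|$ tends to infinity, and so $\widehat{\nu_N}(n) \to 0$.
  It follows that $\nu_N$ converges weakly to the following law $\nu$.
  The coordinates that are not slow are uniform, and independent of each other and of the slow ones.
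  The slow ones equal
  \begin{align*}
    (z_0)^m_k + a^m_k\, X + \epsilon_m b^m_k\, X',
  \end{align*}
  where $X$ and $X'$ are independent and uniform on $[-1/2,1/2]$.

  Let $m$ be the last generation with a slow coordinate, or $m = 1$ if there is none.
  If one of the limits is finite, then all limits in the same variable with smaller exponent vanish.
  So under $\nu$ the variables $z^1, \dots, z^{m-1}$ are constant.
  The slow coordinates of $z^m$ form a run, on which $a^m_k = 0$ except possibly at the last element, and $b^m_k = 0$ except possibly at the first.
  Each end of the run is a point mass, or the image in $\mathbb{T}$ of a law supported on an interval, with density at most twice the uniform one.
  By \eqref{A1}, the law $\mu$ of $z^m$ is admissible. The later generations are uniform and independent of it.

  On the support of $\nu$ we have $\Sigma_1 = c_0 + c_1\Sigma_m$ with constants $c_0, c_1 \geq 0$. Hence
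  \begin{align*}
    \nu(\Sigma_1)\,\nu(1/\Sigma_1) &\leq 1 + \nu(\Sigma_m)\,\nu(1/\Sigma_m) \\
    &\leq 1 + \bigl( \mu(1/v) + 2A\mu(\chi) \bigr)\bigl( \mu(v) + 6 \bigr) \\
    &\lesssim B^2\log^2 B + A\log^2 B.
  \end{align*}
  The second line follows from \eqref{recursion}.
  The third follows from Lemma \ref{block:weight}, because $\mu(\chi) \leq 4$, and $\mu(\chi) = 0$ unless the support of $\mu$ meets $\{P^* \leq 5B\}$.
  Since $W$ and $1/W$ are continuous and $A = B^2$, this proves \eqref{char}.

  Let $w = w_N$ with $N$ large.
  By \eqref{norm} and Theorem \ref{Upper}, $[w]$ tends to infinity with $B$.
  By \eqref{char} and \eqref{norm},
  \begin{align*}
    [w]^{5/4}(\log[w])^{-5/2} \lesssim B^{5/2} \lesssim \|H_1H_2\|_{L^2(w)}. \qedhere
  \end{align*}
\end{proof}

\end{document}
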